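\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\Q}{\mathcal Q}
\newcommand{\RR}{\mathcal R}
\newcommand{\pl}{\partial}
\newcommand{\om}{\omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

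\title{Strain Tensors on Closed Surfaces of Mixed Type and\\ Weyl's Problem for Curvature That Changes Sign}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}\small
{\bf Abstract}\quad Weyl's problem asks for an isometric embedding in $\R^3$ of a given metric on the sphere. Its classical solution requires positive curvature. We solve it, in the class $C^\infty$, for a set of positive measure of metrics whose Gaussian curvature changes sign. The starting point is an infinitesimally rigid star-shaped surface made of two caps of positive curvature and a neck of negative curvature, subject to a Diophantine condition on the neck. On every smooth curve of metrics that passes through its metric transversally to one fixed hyperplane, the embeddable metrics have Lebesgue density one at that point. No symmetry or compatibility condition is imposed on the curve. The hypotheses hold for a dense set of star-shaped surfaces of revolution with a neck. Consequently, for every Gaussian measure of full support, the metrics of non-convex embedded spheres form a set of positive measure. The linear part of the proof solves the strain equation on the whole closed surface, across both parabolic curves, with a fixed loss of derivatives.
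\end{quote}

\section{Introduction and the main results}

A displacement $y$ of a surface $r:S\to\R^3$ changes its metric, to first order, by twice the strain tensor
\[
\Upsilon_r(y)=\sym(dr\cdot dy).
\]
For $y=W+w\mathbf n$ this is the tensor $\sym DW+w\Pi$ of shell theory, where $\Pi$ is the second fundamental form. Estimates for the linear equation $\Upsilon_r(y)=h$ govern the stiffness of thin shells. The nonlinear equation behind it is
\begin{equation}\label{weyl}
dr\cdot dr=g,
\end{equation}
and on the sphere this is Weyl's problem. What is known about either equation depends on the sign of the Gaussian curvature $\kappa$.
\begin{itemize}
\item For $\kappa>0$ the equations are elliptic. Nirenberg \cite{Ni} and Pogorelov \cite{Po} proved that every smooth metric of positive curvature on the sphere embeds smoothly. For $\kappa\ge0$ there is a $C^{1,1}$ embedding \cite{GL,HZ}.
\item For $\kappa<0$ they are hyperbolic. On non-characteristic regions, strain estimates give the thickness exponent $4/3$ in Korn's inequality \cite{Har,Yao}.
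\item When $\kappa$ changes sign they are of mixed type. One can embed a neighborhood of a point where $d\kappa\ne0$ \cite{Lin,Han}, and thin strips around certain closed parabolic curves \cite{Do,Cao}. Chen and Yao solved the strain equation on a band containing one parabolic curve \cite{CY1}, and then obtained a rigidity estimate and the exponent $4/3$ for such bands \cite{CY2}.
\end{itemize}
Every non-convex closed surface falls in the third case. Here the global existence results known to us concern special metrics, namely rotationally invariant ones \cite{En} and a class of metrics on the torus \cite{HL}. Some metrics on the sphere have no $C^2$ isometric embedding at all \cite{Gr}. The methods for a band use the fact that asymptotic lines leave through its boundary. On a closed surface these lines are trapped, and resonances occur. Cohn-Vossen's non-rigid surfaces of revolution \cite{CV} and the non-rigid tight surfaces of \cite{GQRZ} are examples.

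This paper has two objectives.
\begin{itemize}
\item {\bf The strain equation on a closed surface.} We solve $\Upsilon_r(y)=h$ for every smooth $h$, with a rigidity estimate that has no boundary terms.
\item {\bf Weyl's problem with sign-changing curvature.} We solve \eqref{weyl} smoothly for most metrics, in the sense of measure, near the metric of such a surface.
\end{itemize}
Three tools are used: (1) {\bf normal coordinates} on the region of negative curvature, in which the strain operator becomes a family of harmonic oscillators; (2) {\bf small divisor estimates} for these oscillators; (3) a {\bf Newton scheme} that corrects the surface and the coordinates together and discards resonant parameters.

We turn to the statements. Let $S$ be the two-sphere and $\bar r:S\to\R^3$ a smooth embedding, with metric $\bar g$. Smooth means $C^\infty$, and $|\cdot|_k$ is the $C^k$ norm.

\medskip
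{\bf Curvature assumptions.} The surface is star-shaped, that is,
\begin{equation}\label{star}
\bar r/|\bar r|\ \text{ is a diffeomorphism onto the unit sphere.}
\end{equation}
There is a closed annulus $\A\subset S$, the \emph{neck}, with boundary circles $\Gamma_\pm$ and unit tangent $\tau$ along them, such that
\begin{gather}
\kappa<0\ \text{inside }\A,\qquad \kappa>0\ \text{outside }\A,\qquad d\kappa\ne0\ \text{ and }\ \Pi(\tau,\tau)\ne0\ \text{ on }\Gamma_\pm;\label{curv}\\
\text{every asymptotic line in $\A$ joins $\Gamma_-$ to $\Gamma_+$.}\label{cross}
\end{gather}
The two components of $S\setminus\A$ are called the \emph{caps}. An example is the dumbbell $|r|=2/(2-\cos2\varphi)$, where $\varphi$ is the polar angle.

\medskip
{\bf Non-resonance assumptions.} Go from $\Gamma_-$ to $\Gamma_+$ along one family of asymptotic lines and return along the other. This defines a diffeomorphism $T$ of $\Gamma_-$, together with a lift to the universal cover. Let $\bar\om/2$ be its rotation number, counted in full turns. It is nonzero, and we orient $\Gamma_-$ so that $\bar\om>0$. A second number $\bar\beta$, the average over the neck of a potential, is defined in \eqref{beta}. For $p=(\om,\beta)$ and integers $n\ge1$ and $m$, set
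\begin{equation}\label{mu}
\mu^1_{nm}(p)=n(2m-\om n),\qquad \mu^2_{nm}(p)=\om n(2m+1-\om n)+\beta .
\end{equation}
With $\bar p=(\bar\om,\bar\beta)$, we assume that
\begin{equation}\label{dio}
|\mu^i_{nm}(\bar p)|\ge n^{-1/32}\quad\text{for $i=1,2$, all $m$, and all large $n$.}
\end{equation}
The condition for $i=1$ involves only $\bar\om$, and it is what makes $\bar\beta$ well defined. For each $\bar\beta$, \eqref{dio} holds for almost every $\bar\om>0$. We also assume infinitesimal rigidity:
\begin{equation}\label{rig}
\text{every smooth solution of $\Upsilon_{\bar r}(y)=0$ has the form $y=c+c'\times\bar r$, with $c,c'\in\R^3$.}
\end{equation}

The first result is linear.

\begin{thm}\label{t1}
Let $\bar r$ satisfy \eqref{star}--\eqref{rig}. There is an integer $d_0$ such that, for every smooth symmetric $2$-tensor $h$, the equation $\Upsilon_{\bar r}(y)=h$ has a smooth solution with
\[
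|y|_k\le C_k|h|_{k+d_0}\qquad(k\ge0).
\]
Any two $C^2$ solutions differ by a field $c+c'\times\bar r$.
\end{thm}

The next theorem is the main result. A metric is called \emph{embeddable} if it is induced by a smooth embedding of $S$ in $\R^3$.

\begin{thm}\label{t2}
Let $\bar r$ satisfy \eqref{star}--\eqref{rig}. There are an integer $k_0$ and a nonzero continuous linear functional $\Omega$ on smooth symmetric $2$-tensors with the following property. For each $h$ with $\Omega(h)\neq0$ there are $c,C>0$ such that, if $0<\ell\le c$ and $(g_t)_{|t|\le\ell}$ is a smooth family of smooth metrics with
\begin{equation}\label{family}
|g_0-\bar g|_{k_0}\le\ell,\qquad |\pl_tg_t-h|_{k_0}\le c,
\end{equation}
then, for all $t\in[-\ell,\ell]$ outside a set of measure at most $C\ell^{1+1/65}$, there is a smooth embedding $r_t:S\to\R^3$ with
\[
dr_t\cdot dr_t=g_t,\qquad |r_t-\bar r|_2\le C\ell .
\]
\end{thm}

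In particular, on any smooth curve of metrics through $\bar g$ whose velocity is not in the hyperplane $\ker\Omega$, the embeddable metrics have density one at $\bar g$. The curvature of all these metrics changes sign. By a partition of unity, $h$ can be taken with support in a disc as small as we wish. Thus \emph{every} metric near $\bar g$ embeds isometrically after that disc is removed.

\medskip
{\bf Application to random metrics.} The assumptions are satisfied by many surfaces, and they yield a set of embeddable metrics of positive measure.

\begin{thm}\label{t3}
Let $r_*$ be a smooth surface of revolution, about an axis through the origin, that satisfies \eqref{star} and \eqref{curv}.

$(i)$ It is a $C^\infty$ limit of surfaces of revolution satisfying \eqref{star}--\eqref{rig}.

$(ii)$ Let $\mathbb P$ be a Gaussian measure of full support on the Fr\'echet space of all smooth symmetric $2$-tensors on $S$. In every neighborhood of the metric of $r_*$, the embeddable metrics form a set of positive $\mathbb P$-measure.
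\end{thm}

To our knowledge, no earlier theorem solves Weyl's problem for a set of positive measure of metrics with sign-changing curvature. The result is perturbative, and nothing is claimed about the exceptional parameters in Theorem \ref{t2}.

Section 1.1 outlines the proofs. Section 2 introduces the normal coordinates and reduces the strain equation to a scalar one. Theorem \ref{t1} is proved in Section 3, and Theorems \ref{t2} and \ref{t3} in Section 4.

\subsection{Overview of the proof strategy}

On a star-shaped surface the strain equation is equivalent to one formally self-adjoint equation of second order for the radial displacement. If $T$ is conjugate to a rotation, the neck has coordinates $(s,x)$ in which the operator is
\[
-\pl_s^2-\om^2(s^2-1)\pl_x^2+V(s,x),\qquad |s|\le1 .
\]
Replace $V$ by its average $\beta$. On the Fourier mode $e^{inx}$ we then have a harmonic oscillator, with eigenvalues $\mu^2_{nm}$. Its turning points are the two parabolic curves, so the change of type requires no separate construction. The modes with small eigenvalues are far apart, and their eigenfunctions concentrate on the neck. For these two reasons $V-\beta$ and the geometry of the caps contribute only terms of lower order. A compactness-uniqueness argument, as in \cite{CY2}, removes them. We add an imaginary second-order term of size $1/N$. It makes the operator elliptic, and it confines the arithmetic conditions to frequencies $n\le N$.

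For the nonlinear problem the unknowns are the surface, a reparametrization of the metric, and the number $\om$. The equations are \eqref{weyl} and the requirement that $(s,x)$ be normal coordinates. Linearizing the second equation produces the divisors $\mu^1_{nm}$. We apply Newton's method on a nested family of intervals of the parameter $t$. The functional $\Omega$ is the first variation of $\om$. Since $\Omega(h)\ne0$, each resonance is crossed at nonzero speed, and few intervals are lost.

Several ideas come from elsewhere. The relation between hyperbolic boundary problems and circle maps goes back to John \cite{Jo} and Arnold \cite{Ar}; see \cite{CL} for internal waves. The local form of the coordinates is Cibrario's classical normal form for Tricomi equations. Separation of resonant modes is due to Craig and Wayne \cite{CW}, and straightening the principal part inside a small divisor iteration is used for water waves in \cite{IP}. Newton's method with an approximate right inverse is the scheme of Moser and Zehnder \cite{Ze}.

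\section{Normal coordinates and the strain operator}

We write $\|\cdot\|_k$ for the $H^k$ norm and $\|\cdot\|=\|\cdot\|_0$. Put $\T=\R/2\pi\mathbb Z$, $\jb n=1+|n|$ and $q(s)=s^2-1$. The constants $c,C,C_k$ never depend on the truncation parameter $N$. We use freely the standard interpolation inequalities, the tame estimates for products, compositions, inverse maps and elliptic equations, and smoothing operators; see \cite{Ham,Ho}. We also use Yoccoz's theorem \cite{Yo}: a smooth circle diffeomorphism with Diophantine rotation number is smoothly conjugate to a rotation. Under \eqref{dio} with $i=1$, it applies to $T$.

\begin{lem}\label{lnormal}
Under \eqref{curv} and \eqref{cross}, $T$ is a smooth diffeomorphism with nonzero rotation number. If $T$ is smoothly conjugate to a rotation, there are smooth coordinates $(s,x)\in[-1,1]\times\T$ on $\A$ in which
\begin{equation}\label{nf}
\Pi=\Pi_{xx}\,(dx^2+\bar\om^2q\,ds^2),\qquad \Pi_{xx}\neq0 .
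\end{equation}
\end{lem}

\begin{proof}
Near $\Gamma_\pm$ take $\sigma=-\kappa$ as one coordinate. Take a second coordinate $x'$ that is constant on the curves $\Pi$-orthogonal to the level curves of $\kappa$. By \eqref{curv}, $\Pi=\Pi_{x'x'}(dx'^2-\sigma b^2d\sigma^2)$ with $b>0$ smooth. Put $\sigma=w^2$, and let the sign of $w$ label the two families. The asymptotic lines solve
\begin{equation}\label{asym}
dx'/dw=2w^2b(x',w^2).
\end{equation}
So each boundary point is the end of one line of each family, and $T$ is a smooth diffeomorphism.

On the universal cover of $\A$, let $u_1$ and $u_2$ be the points of $\Gamma_-$ joined to a given point by the two families. Along a line of the first family, $u_1$ is constant and $u_2$ moves strictly monotonically from $u_1$ to $T(u_1)$. Hence the lift of $T$ has no fixed point, and its rotation number is nonzero.

Choose a coordinate of period $2\pi$ on $\Gamma_-$ in which $T(u)=u+\pi\bar\om$. Then $(u_1,u_2)$ maps the cover bijectively onto the strip $0\le u_2-u_1\le\pi\bar\om$, and it is a diffeomorphism in the interior. Define $x$ and $s$ by
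\[
x=\frac{u_1+u_2}2,\qquad \bar\om\int_{-1}^s\sqrt{1-s'^2}\,ds'=\frac{u_2-u_1}2 .
\]
Then $\Pi$ is proportional to $du_1du_2=dx^2+\bar\om^2q\,ds^2$.

Near $\Gamma_-$, the functions $u_1,u_2$ are the restrictions to the two signs of $w$ of one smooth first integral $I$ of \eqref{asym}. By \eqref{asym} and Whitney's theorem on even functions \cite{Wh},
\[
I=I_0(x',w^2)+w^3I_1(x',w^2),
\]
where $I_0,I_1$ are smooth, and $\pl_{x'}I_0\ne0$, $I_1\ne0$ at $w=0$. Thus $x=I_0$, while $\sigma^{3/2}|I_1|$ equals $(1+s)^{3/2}$ times a smooth positive function of $s$. Taking the power $2/3$ shows that $(s,x)$ is a smooth chart up to $\Gamma_-$. At $\Gamma_+$ use $u_1+\pi\bar\om$ in place of $u_1$. Finally, $\Pi_{xx}\neq0$ because $\Pi\ne0$ on $\A$.
\end{proof}

We fix these coordinates and extend them to a chart $\{|s|<1+2\ve_0\}$, with $\ve_0\le1/2$, on whose closure $\Pi_{xx}\ne0$. We also fix the following objects:
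\begin{itemize}
\item an area element $dA$ on $S$ equal to $ds\,dx$ in the chart;
\item a cutoff $0\le\chi(s)\le1$ supported in the chart, with $\chi=1$ for $|s|\le1+\ve_0$;
\item a linear extension operator $\mathcal E$ from $\A$ to functions supported in the chart, bounded in every $C^k$ \cite{Se}.
\end{itemize}
The mean of a function on $\A$ is
\[
\M F=\frac1{2\pi^2}\int_\A\frac{F\,ds\,dx}{\sqrt{1-s^2}} .
\]

Now let $r$ be close to $\bar r$. Put $f=1/|r|$ and $\nu=fr$. Let $G$ be the pull-back by $\nu$ of the round metric, and $\nabla$ its connection. For a function $\zeta$ and a symmetric tensor $h$, define, with respect to $G$,
\[
A_\zeta=\nabla^2\zeta+\zeta G,\qquad A=A_f,\qquad h^c=(\tr h)G-h,\qquad \C h=\dv\dv h^c+\tr h .
\]
The functions $c\cdot\nu$, $c\in\R^3$, are called \emph{linear}. Let $\mathcal G$ be the inverse of $\Delta+2$ on their orthogonal complement.

\begin{lem}\label{lred}
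$(i)$ $\Pi$ is a nowhere vanishing multiple of $A$.

$(ii)$ Write a displacement as $y=\zeta\nu+f^{-1}d\nu(Z+\zeta\nabla f)$, with $Z$ tangent to $S$. Then
\begin{equation}\label{strain}
f^2\,\Upsilon_r(y)=\sym\nabla Z+\zeta A .
\end{equation}

$(iii)$ We have $\C\sym\nabla Z=0$, and $\C h$ is orthogonal to the linear functions. There is a fixed linear operator $\mathcal Z$ on the round sphere, bounded from $H^k$ to $H^{k+1}$ for all $k$, such that after transport by $\nu$
\begin{equation}\label{dec}
h=\sym\nabla(\mathcal Zh)+(\mathcal G\C h)\,G .
\end{equation}

$(iv)$ The operator
\[
L_r\zeta:=\C(\zeta A)=A^c:A_\zeta=\dv(A^c\nabla\zeta)+(\tr A)\zeta
\]
is formally self-adjoint and annihilates the linear functions. The surface is infinitesimally rigid if and only if $L_r$ annihilates no other smooth function.
\end{lem}

\begin{proof}
The vector $f\nu+d\nu(\nabla f)$ is normal to the surface, and its differential is $d\nu\circ A$. This gives $(i)$.

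For $y=\zeta\nu+d\nu(Y)$ we have $dy=\nu(d\zeta-Y^\flat)+d\nu(\zeta I+\nabla Y)$, and $dr=f^{-1}d\nu-f^{-2}\nu\,df$. Hence
\[
f^2\Upsilon_r(y)=f\zeta G+\sym\nabla(fY)-\sym(df\otimes d\zeta),
\]
which is \eqref{strain} with $Z=fY-\zeta\nabla f$.

The operator $-\C$ is the linearized scalar curvature at $G$. Since $G$ has constant curvature, $\C\sym\nabla Z=0$. The trace-free part of $\sym\nabla$ is elliptic. It is onto, because the sphere has no holomorphic quadratic differentials. So $h=\sym\nabla Z+\psi G$. A linear $\psi$ satisfies $\psi G=-\nabla^2\psi$, so we may take $\psi$ orthogonal to the linear functions. Applying $\C$ gives $\C h=(\Delta+2)\psi$, and $(iii)$ follows.

The Ricci identity gives $\dv A^c=0$, and hence the formulas for $L_r$. By \eqref{strain} and \eqref{dec}, $L_r\zeta=0$ exactly when $\zeta$ is the radial component of a solution of $\Upsilon_r(y)=0$. The radial component of $c+c'\times r$ is $c\cdot\nu$. If $\zeta=0$, then $Z$ is a Killing field of $G$, and $y=c'\times r$. This proves $(iv)$.
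\end{proof}

At a minimum point of $f$ the form $A$ is positive definite. So for $\bar r$ it is positive definite on one cap. By \eqref{nf}, $A_{xx}>0$ in the chart, and therefore $A$ is positive definite on the other cap too.

Let $J\,dA$ be the area element of $G$, and put $\rho=(\chi A_{xx}/J+1-\chi)^{-1/2}$. Define
\begin{equation}\label{P}
\PP_ru=-\rho JL_r(\rho u)=-\dv(a\nabla u)+Vu,\qquad V=-\rho JL_r\rho,
\end{equation}
where $a=\rho^2JA^c$ is contravariant and the divergence refers to $dA$. Put also
\begin{equation}\label{e}
e_1=\Pi_{sx}/\Pi_{xx},\qquad e_2=\Pi_{ss}/\Pi_{xx}-\om^2q .
\end{equation}
Where $\chi=1$ we have
\begin{equation}\label{a}
a^{ss}=1,\qquad a^{sx}=-e_1,\qquad a^{xx}=\om^2q+e_2 .
\end{equation}
We denote by $e=e(r,\om)$ the restriction of $(e_1,e_2)$ to $\A$. Thus $e(\bar r,\bar\om)=0$. The second invariant is
\begin{equation}\label{beta}
\beta(r)=\M V,\qquad\bar\beta=\beta(\bar r).
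\end{equation}
It depends smoothly on the restriction to $\A$ of the $4$-jet of $r$. A bar on $a,V,\rho,\nu,\PP$ refers to $\bar r$.

By \eqref{dio}, $\bar\om$ is irrational. So there are $\gamma>0$ and $n_0$ such that, for all $m$,
\begin{equation}\label{dio2}
|\mu^1_{nm}(\bar p)|\ge2\gamma n^{-1/32}\quad(n\ge1),\qquad |\mu^2_{nm}(\bar p)|\ge2\gamma n^{-1/32}\quad(n\ge n_0).
\end{equation}

\begin{dfn}
A pair $p=(\om,\beta)$ is \emph{$N$-nonresonant} if, for all $m$,
\[
|\mu^1_{nm}(p)|\ge\gamma n^{-1/8}\quad(1\le n\le N),\qquad |\mu^2_{nm}(p)|\ge\gamma n^{-1/8}\quad(n_0\le n\le N).
\]
\end{dfn}

The following ordinary differential equation will be used twice.

\begin{lem}\label{lode}
If $\psi,F,H$ are smooth on $[-1,1]$ and $2q\psi'+q'\psi=F+qH$, then
\[
|\psi|_j\le C_j(|F|_j+|H|_{j-1})\qquad(j\ge1).
\]
If $\M F=0$, the equation with $H=0$ has a smooth solution.
\end{lem}

\begin{proof}
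The left side equals $-2\sqrt{1-s^2}\,(\sqrt{1-s^2}\,\psi)'$. Put $\sigma=1+s$, $\tilde F=F/\sqrt{2-\sigma}$ and $\tilde H=H\sqrt{2-\sigma}$. Integration from $s=-1$ gives
\[
2\sqrt{2-\sigma}\,\psi=-\int_0^1t^{-1/2}\tilde F(t\sigma)\,dt+\sigma\int_0^1t^{1/2}\tilde H(t\sigma)\,dt .
\]
The $\sigma$-derivative of the last term is $\tilde H(\sigma)-\frac12\int_0^1t^{1/2}\tilde H(t\sigma)\,dt$. This proves the estimate on $[-1,0]$, and integration from $s=1$ proves it on $[0,1]$. When $H=0$ and $\M F=0$, the two formulas define the same function, which is smooth at both ends.
\end{proof}

We next linearize $e$ in tangential directions. Let $X=\xi\pl_x+\eta\pl_s$ and $B=\Pi/\Pi_{xx}$. The variation $\dot r=dr(X)$ changes $B$ by $\mathcal L_XB-(\mathcal L_XB)_{xx}B$. Hence, on $\A$,
\begin{equation}\label{De}
\big|De\,(dr(X),\dot\om)-\D_\om(X,\dot\om)\big|_0\le C|e|_1|X|_1,
\end{equation}
where
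\[
\D_\om(X,\dot\om)=\big(\xi_s+\om^2q\eta_x,\ \ \om^2(2q\eta_s+q'\eta-2q\xi_x)-2\om\dot\om q\big).
\]
Let $F^{\le N}$ denote the part of $F$ with Fourier modes $|n|\le N$ in $x$.

\begin{lem}\label{lcoh}
Let $p$ be close to $\bar p$ and $N$-nonresonant. For each smooth $F=(F_1,F_2)$ on $\A$ there is a smooth solution of $\D_\om(X,\dot\om)=F^{\le N}$, linear in $F$, with
\[
\dot\om=\M F_2/\om,\qquad |X|_k\le C_k|F|_{k+5}.
\]
\end{lem}

\begin{proof}
Put $s=-\cos\vartheta$ with $\vartheta\in\T$, and $\Theta=\xi+\om\eta\sin\vartheta$. The two equations are the odd and even parts in $\vartheta$ of
\[
\Theta_\vartheta-\om\sin^2\vartheta\,\Theta_x=F_1^{\le N}\sin\vartheta+\dot\om\sin^2\vartheta-F_2^{\le N}/(2\om).
\]
We solve this for each Fourier mode. For $n=0$ the stated value of $\dot\om$ makes the mean of the right side vanish, and we take $\Theta_0(0)=0$. For $0<|n|\le N$ the monodromy is $e^{i\pi\om n}$, and $|e^{i\pi\om n}-1|\ge c|n|^{-9/8}$. So there is a smooth periodic solution with $|\Theta_n|_1\le C\jb n^3|F_n|_0$.

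By Whitney's theorem, the even part of $\Theta_n$, and its odd part divided by $\om\sin\vartheta$, are smooth functions $\xi_n,\eta_n$ of $s$. They satisfy $|X_n|_0\le C\jb n^3|F_n|_0$. Use the first equation to estimate $\xi_n$, and Lemma \ref{lode} with the second to estimate $\eta_n$. This gives
\[
|X_n|_j\le C_j\big(|F_n|_j+\jb n|X_n|_{j-1}\big)\qquad(j\ge1).
\]
By induction, for $j\le k$,
\[
\jb n^{k-j}|X_n|_j\le C_k\sum_{i\le j}\jb n^{k-i+3}|F_n|_i\le C_k\jb n^{-2}|F|_{k+5}.
\]
Now sum over $n$.
\end{proof}

\section{Proof of Theorem \ref{t1}}

The Newton scheme will need estimates that are uniform over a class of operators. Put $a_\om=\pl_s\otimes\pl_s+\om^2q\,\pl_x\otimes\pl_x$.

\begin{dfn}
An operator $\PP u=-\dv(a\nabla u)+Vu$, with smooth real coefficients and $a$ symmetric, is \emph{$N$-admissible} if:
\begin{itemize}
\item $a=a_\om$ on $\A$ for some $\om$, and $a^{ss}=1$ for $|s|\le1+\ve_0$;
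\item $(\om,\beta)$ is $N$-nonresonant, where $\beta=\M V$;
\item $|a-\bar a|_{13}+|V-\bar V|_{13}+|\om-\bar\om|\le c_0$.
\end{itemize}
Here $c_0>0$ is a small constant, fixed in the proofs below.
\end{dfn}

The operator $\bar\PP$ is $N$-admissible for every $N\ge1$. We set
\[
R=-\chi\,\pl_x^2,\qquad \PP_N=\PP+\frac iNR,\qquad z(s)=\max(|s|-1,0).
\]

Let $v$ be a rapidly decreasing function on $\R$, and $F=-v''+(\om^2n^2q+\beta+i\lambda)v$ with $\lambda$ real. Multiply by $z^{2j}\bar v$, where $j\ge1$, and take real parts. Since $q\ge2z$ for $|s|\ge1$, we obtain
\begin{equation}\label{en}
\|z^jv'\|^2+2\om^2n^2\int z^{2j+1}|v|^2\le\re\int z^{2j}F\bar v+|\beta|\,\|z^jv\|^2+j(2j-1)\|z^{j-1}v\|^2 ,
\end{equation}
where $z^0=1$.

\begin{lem}\label{lherm}
Let $n\ge1$, and let $\Phi$ be a real normalized eigenfunction of $-\pl_s^2+\om^2n^2q+\beta$ on $\R$, with eigenvalue $|\mu|\le n^{1/4}$. Then $\|z\Phi\|\le Cn^{-2/3}$. If $W(s)$ is smooth and supported in $[-2,2]$, and $\M W=0$, then
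\[
\Big|\int W\Phi^2\,ds\Big|\le C|W|_3\,n^{-2/3}.
\]
\end{lem}

\begin{proof}
Let $Y=\int z^3\Phi^2$. H\"older's inequality gives $\|z\Phi\|^2\le Y^{2/3}$. So \eqref{en} with $j=1$ gives $n^2Y\le C(n^{1/4}Y^{2/3}+1)$. Hence $Y\le Cn^{-2}$, which proves the first claim.

By Lemma \ref{lode} and extension, there is a compactly supported $\psi$ with $|\psi|_3\le C|W|_3$ and $2q\psi'+q'\psi=W$ on $[-1,1]$. Then $|W-2q\psi'-q'\psi|\le C|W|_3\,z$ on $\R$. With $Q=\om^2n^2q+\beta-\mu$ we have $(\Phi^2)'''=4Q(\Phi^2)'+2Q'\Phi^2$. Testing against $\psi$ gives
\[
2\om^2n^2\int(2q\psi'+q'\psi)\Phi^2=\int\big(\psi'''+4(\mu-\beta)\psi'\big)\Phi^2 .
\]
The right side is at most $Cn^{1/4}|W|_3$ in absolute value, and $\int z\Phi^2\le\|z\Phi\|$. The second claim follows.
\end{proof}

\begin{lem}\label{lapriori}
If $\PP$ is $N$-admissible, then for all smooth complex $u$ on $S$ and all integers $k\ge2$,
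\begin{equation}\label{apriori}
\|u\|_k\le C_kT_k(u),\qquad T_k(u):=\|\PP_Nu\|_{k+1}+(1+|a|_{k+10}+|V|_{k+10})\|u\|_2 .
\end{equation}
\end{lem}

\begin{proof}
{\bf Step 1. Localization.} Let $\ve\in(0,\ve_0]$ be the number fixed in Step 2. If $c_0$ is small, $a$ is uniformly positive definite outside $\{|s|<1+\ve/4\}$. The tame interior elliptic estimate then bounds the $H^{k+2}$ norm of $u$ outside $\{|s|<1+\ve/2\}$ by $C_kT_k(u)$. Let $\chi_1(s)$ be supported in $\{|s|<1+\ve\}$ and equal to $1$ for $|s|\le1+\ve/2$. The commutator $[\PP_N,\chi_1]$ has order one and is supported in the region just controlled. So $T_k(\chi_1u)\le C_kT_k(u)$.

We may therefore assume that $u$ is supported in $\{|s|<1+\ve\}$, and regard it as a function on $\R\times\T$. Then
\begin{equation}\label{split}
\PP_Nu=Hu+Wu+Eu,
\end{equation}
where
\[
H=-\pl_s^2-(\om^2q+i/N)\pl_x^2+\beta,\qquad W=\chi(V-\beta),\qquad Eu=-\dv((a-a_\om)\nabla u).
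\]
Let $\Lambda$ multiply the mode $e^{inx}$ by $\jb n$. For $b=\sum b_j(s)e^{ijx}$, put $[b]_l=\sum_j\jb j^l\sup_s|b_j|$. For real $l\ge0$ we have $\jb n^l\le2\jb{n'}^l+C_l\jb{n-n'}^l$. Young's inequality therefore gives
\begin{equation}\label{prod}
\|\Lambda^l(bv)\|\le2[b]_0\|\Lambda^lv\|+C_l[b]_l\|v\| .
\end{equation}
Put $Y=\|\Lambda^ku\|+T_k(u)$. By \eqref{prod}, $\|\Lambda^kWu\|\le C_kY$.

\medskip
{\bf Step 2. The contribution of the caps.} Apply \eqref{en} to a mode $v=u_n$ with $n\ne0$, and $F=(Hu)_n$. Since $z\le1$ on the support,
\[
\|z^jv'\|+|n|\,\|z^{j+1}v\|\le C_j\big(|n|^{-1}\|F\|+\|z^{j-1}v\|\big).
\]
The cases $j=3$ and $j=1$ together give $|n|\,\|z^3v'\|+n^2\|z^4v\|\le C(\|F\|+\|v\|)$. For $n=0$, \eqref{en} gives $\|z^4v'\|\le C(\|F\|+\|v\|)$. Hence
\begin{equation}\label{weighted}
\N:=\|z^4\Lambda^{k+2}u\|+\|z^4\Lambda^{k+1}u_s\|\le C\big(\|\Lambda^kHu\|+\|\Lambda^ku\|\big).
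\end{equation}
The tensor $a-a_\om$ vanishes on $\A$, and so it vanishes to infinite order at $s=\pm1$. Its $ss$ component is zero. By Taylor's formula,
\[
Eu=zE'u,\qquad E'u=z^5(b^1u_{xx}+b^2u_{sx}+b^3u_x+b^4u_s),
\]
with $[b^i]_0\le C$ and $[b^i]_k\le C_k(1+|a|_{k+9})$. Thus \eqref{prod} gives
\begin{equation}\label{Eprime}
\|\Lambda^kEu\|\le\|\Lambda^kE'u\|\le C\ve\,\N+C_kT_k(u).
\end{equation}
The constants $C$ in \eqref{weighted} and \eqref{Eprime} depend on neither $k$ nor $\ve$. We fix $\ve$ so small that the term $C\ve\N$ can be absorbed when these inequalities are combined with \eqref{split}. The result is
\begin{equation}\label{HE}
\|\Lambda^kHu\|+\|\Lambda^kE'u\|\le C_kY .
\end{equation}

\medskip
{\bf Step 3. Derivatives in $x$.} On the mode $n\ne0$, the operator $H$ has an orthonormal basis of rescaled Hermite functions. Its eigenvalues are $\mu^2_{|n|m}+in^2/N$, $m\ge0$, and they are $2\om|n|$ apart. Fix $n_1\ge n_0$ such that $\om n>n^{1/4}$ for $n\ge n_1$. Call $n$ \emph{singular} if $n_1\le|n|\le N$ and $|\mu^2_{|n|m}|\le|n|^{1/4}$ for some $m\ge0$. This $m$ is unique. Let $\Phi_n$ be the corresponding eigenfunction, and $\Q$ the orthogonal projection onto the span of the functions $\Phi_n(s)e^{inx}$. It commutes with $H$ and $\Lambda$.

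All other eigenvalues with $|n|\ge n_1$ have modulus at least $|n|^{1/4}$. For $|n|>N$ this holds because $n^2/N\ge|n|$. So \eqref{HE} gives
\begin{equation}\label{nonres}
\|\Lambda^{k+1/4}(1-\Q)u\|\le C_kY .
\end{equation}
On the range of $\Q$, non-resonance gives
\begin{equation}\label{res}
\|\Lambda^{k+1/8}\Q u\|\le C\|\Lambda^{k+1/4}\Q Hu\| .
\end{equation}
Let $W_0(s)$ be the average of $W$ in $x$, so that $\M W_0=0$. By \eqref{split},
\[
\Q Hu=\Q\PP_Nu-\Q zE'u-\Q W(1-\Q)u-\Q W_0\Q u-\Q(W-W_0)\Q u .
\]
We claim that $\Lambda^{k+1/4}$ applied to each term has norm at most $C_kY$. This is clear for the first term. For the second, use $\|z\Phi_n\|\le C|n|^{-2/3}$ and \eqref{HE}. For the third, use \eqref{prod} and \eqref{nonres}. For the fourth, use the second claim of Lemma \ref{lherm}.

For the last term we show that distinct singular $n,n'$ satisfy
\begin{equation}\label{sep}
\jb n^{1/4}\le C|n-n'| .
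\end{equation}
Put $l=|n-n'|$. We may assume that $l<|n|/2$. Then $n,n'$ have the same sign and comparable size, and $l\le N$. Both $\om|n|$ and $\om|n'|$ are within $C|n|^{-3/4}$ of odd integers. So $\om l$ is within $C|n|^{-3/4}$ of an even integer. The condition on $\mu^1$ gives $\gamma l^{-9/8}\le C|n|^{-3/4}$, that is, $l\ge c|n|^{2/3}$. This proves \eqref{sep}. The proof of \eqref{prod} now yields
\[
\|\Lambda^{k+1/4}\Q(W-W_0)\Q u\|\le C[W]_1\|\Lambda^ku\|+C_k[W]_{k+1}\|u\|\le C_kY,
\]
and the claim is proved.

By \eqref{nonres} and \eqref{res}, $\|\Lambda^{k+1/8}u\|\le C_k(\|\Lambda^ku\|+T_k(u))$. Interpolating $\|\Lambda^ku\|$ between $\|\Lambda^{k+1/8}u\|$ and $\|u\|$, we conclude that
\begin{equation}\label{tang}
\|\Lambda^ku\|\le C_kT_k(u).
\end{equation}

\medskip
{\bf Step 4. Derivatives in $s$.} Since $a^{ss}=1$, the equation expresses $u_{ss}$ through $\PP_Nu$, $u_{sx}$, $u_{xx}$ and terms of lower order. Differentiate it $k-2$ times in $s$ and use the product estimates. This gives
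\[
\|\pl_s^ku\|\le C_k\Big(\sum_{j<k}\|\pl_s^j\pl_x^{k-j}u\|+\|u\|_{k-1}+T_k(u)\Big).
\]
By Plancherel's theorem, for any $\delta>0$ the first two terms in the parentheses are at most $\delta\|\pl_s^ku\|+C_{k,\delta}\|\Lambda^ku\|$. With \eqref{tang}, this proves \eqref{apriori}.
\end{proof}

By Lemma \ref{lred} and \eqref{rig}, the smooth kernel of $\bar\PP$ is spanned by the three functions $\bar\nu^i/\bar\rho$. Let $\B$ be the orthogonal projection onto it in $L^2(dA)$. Since $\bar\PP$ is symmetric, $\bar\PP+\B$ is injective on smooth functions.

\begin{thm}\label{tinv}
The operator $\bar\PP+\B$ is injective on distributions. If $c_0$ is small, $N$ is large and $\PP$ is $N$-admissible, then $\PP_N+\B$ is invertible on $C^\infty(S)$. The solution of $(\PP_N+\B)u=F$ satisfies
\begin{equation}\label{tame}
\|u\|_k\le C_k\big(\|F\|_{k+1}+(1+|a|_{k+10}+|V|_{k+10})\|F\|_4\big)\qquad(k\ge2).
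\end{equation}
\end{thm}

\begin{proof}
{\bf Step 1.} The principal symbol of $\PP_N$ does not take values in $(-\infty,0]$ on nonzero covectors. Indeed, if its imaginary part vanishes, then either $\chi=0$ and $a$ is positive definite, or the covector is a multiple of $ds$ and $a^{ss}>0$. So $\PP_N+\B$ is elliptic. It has index zero, since its symbol is linearly homotopic to that of a Laplacian. Injectivity therefore implies invertibility.

\medskip
{\bf Step 2.} Consider $\PP=\bar\PP$. Suppose that $N_j\to\infty$, that $\|u_j\|_2=1$, and that $(\bar\PP_{N_j}+\B)u_j\to0$ in $C^\infty$. By Lemma \ref{lapriori}, a subsequence converges in $C^\infty$ to a nonzero element of the kernel of $\bar\PP+\B$. This is impossible.

It follows that $\bar\PP_N+\B$ is invertible for large $N$. It also follows that, for fixed smooth $F$, the solutions $u_N$ stay bounded in $H^2$, and hence in every $H^k$. A limit of them solves $(\bar\PP+\B)u=F$. So $\bar\PP+\B$ maps $C^\infty$ onto $C^\infty$. By symmetry it is injective on distributions.

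\medskip
{\bf Step 3.} We claim that $\|u\|_2\le C\|(\PP_N+\B)u\|_4$ if $c_0$ is small and $N$ is large. Otherwise there are $N_j\to\infty$, $N_j$-admissible operators $\PP^j$ whose coefficients tend to those of $\bar\PP$ in $C^{13}$, and functions $u_j$ with
\[
\|u_j\|_2=1,\qquad \|(\PP^j_{N_j}+\B)u_j\|_4\to0 .
\]
By Lemma \ref{lapriori} with $k=3$, a subsequence converges in $H^2$. Its limit is a nonzero solution of $(\bar\PP+\B)u=0$, contrary to Step 2. The claim gives injectivity, and together with \eqref{apriori} it gives \eqref{tame}.
\end{proof}

We now return to the strain equation, on surfaces for which $(s,x)$ are only approximately normal coordinates.

\begin{pro}\label{pstrain}
There are $d_0$ and $c>0$ with the following property. Let $|r-\bar r|_{d_0}+|\om-\bar\om|\le c$, let $N\ge1/c$, and let $(\om,\beta(r))$ be $N$-nonresonant. Then there is a linear map $h\mapsto y$ on smooth tensors such that
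\begin{gather}
|y|_k\le C_k\big(|h|_{k+d_0}+|r|_{k+d_0}|h|_{d_0}\big)\qquad(k\ge0),\label{y1}\\
|\Upsilon_r(y)-h|_0\le C\big(N^{-1}+|e(r,\om)|_1\big)|h|_{d_0}.\label{y2}
\end{gather}
\end{pro}

\begin{proof}
In $\PP_r$, add $\mathcal Ee_1$ to $a^{sx}$ and subtract $\mathcal Ee_2$ from $a^{xx}$. By \eqref{a}, the resulting operator $\PP$ is $N$-admissible. Solve
\[
(\PP_N+\B)u=F:=-\rho J\,\C(f^2h).
\]
Put $\zeta=\rho\re u$ and $Z=\mathcal Z(f^2h-\zeta A)$, and define $y$ as in Lemma \ref{lred}$(ii)$. Estimate \eqref{y1} follows from \eqref{tame}, Sobolev's inequality and the tame calculus.

The real part of the equation reads
\[
\rho J\,\C(f^2h-\zeta A)=\PP_r\re u-F=-\B\re u+F',\qquad F'=(\PP_r-\PP)\re u+N^{-1}R\im u .
\]
Here $|F'|_0\le C(N^{-1}+|e|_1)|h|_{d_0}$. By Lemma \ref{lred}$(iii)$, the left side is orthogonal in $L^2(dA)$ to the functions $\nu^i/\rho$. These are close to a basis of the range of $\B$. Hence $|\B\re u|_0\le C|F'|_0$, and so $|\C(f^2h-\zeta A)|_0\le C|F'|_0$. By \eqref{strain} and \eqref{dec},
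\[
f^2\big(h-\Upsilon_r(y)\big)=\big(\mathcal G\C(f^2h-\zeta A)\big)G .
\]
Since $\mathcal G$ maps $L^2$ into $H^2\subset C^0$, this proves \eqref{y2}.
\end{proof}

{\bf Proof of Theorem \ref{t1}.} Apply Proposition \ref{pstrain} to $(\bar r,\bar\om)$, for which $e=0$, and let $N\to\infty$. A subsequence of the displacements converges in $C^\infty$ to a solution with the stated bounds.

Let $y\in C^2$ satisfy $\Upsilon_{\bar r}(y)=0$, and let $\zeta$ be its radial component. Then $u=\zeta/\bar\rho$ satisfies $\bar\PP u=0$ in the sense of distributions. Hence $(\bar\PP+\B)(u-\B u)=0$, and $u=\B u$ by Theorem \ref{tinv}. So $\zeta$ is linear. As in Lemma \ref{lred}$(iv)$, $y=c+c'\times\bar r$. \hfill$\Box$

\section{Proofs of Theorems \ref{t2} and \ref{t3}}

For a smooth symmetric tensor $h$, solve $2\Upsilon_{\bar r}(y)=h$ and define
\begin{equation}\label{Om}
\Omega(h)=-\M\big(D_re_2(\bar r,\bar\om)\,y\big)/\bar\om .
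\end{equation}
Rigid motions do not change $e$. So Theorem \ref{t1} shows that $\Omega$ is well defined, linear and continuous. The next lemma shows that $\Omega\ne0$. Its proof uses only \eqref{star} and \eqref{nf}.

\begin{lem}\label{ltwist}
There is a smooth function $\psi(s)$, compactly supported in $(-1,1)$, such that the variation $f\mapsto f+t\psi$, with $\nu$ fixed, has $\M\dot e_2\ne0$.
\end{lem}

\begin{proof}
We have $\dot A=A_\psi$, so $\dot e_2=\psi''/A_{xx}+O(|\psi'|+|\psi|)$. Take $\psi=\psi_0((1+s)/\delta)$, where $\psi_0\in C_0^\infty(0,\infty)$ is nonnegative and nonzero. As $\delta\to0$,
\[
\M\dot e_2=c\,\delta^{-3/2}\int_0^\infty\psi_0''\,\sigma^{-1/2}d\sigma+O(\delta^{-1/2}),\qquad c>0 .
\]
The integral equals $\frac34\int\psi_0\,\sigma^{-5/2}d\sigma$, which is positive.
\end{proof}

Identify $S$ with the unit sphere. For a small tangent vector field $v$, let $\phi_v$ be the diffeomorphism $P\mapsto(P+v(P))/|P+v(P)|$. Our unknown is $U=(r,v,\om)$, near $\bar U=(\bar r,0,\bar\om)$. Put $p(U)=(\om,\beta(r))$ and
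\[
\F(U,g)=\big(dr\cdot dr-\phi_v^*g,\ \ e(r,\om)\big).
\]
If $\F(U,g)=0$, then $r\circ\phi_v^{-1}$ is an isometric embedding of $g$. Let $d$ be a large integer. For $U$ close to $\bar U$ in $C^d$, $g$ bounded in $C^d$ and $|U'|_d$ small, we have
\begin{equation}\label{F}
\begin{gathered}
|\F(U,g)|_k\le C_k(|U|_{k+d}+|g|_k),\qquad |D\F\,U'|_0\le C|U'|_d,\\
|\F(U+U',g)-\F(U,g)-D\F\,U'|_0\le C|U'|_d^2 .
\end{gathered}
\end{equation}
Here $D\F$ is the derivative in $U$ at $(U,g)$.

\begin{pro}\label{pinv}
If $d$ is large, there is $c>0$ with the following property. Let $|U-\bar U|_d\le c$, let $N\ge1/c$, and let $p(U)$ be $N$-nonresonant. Then there is a linear operator $\RR=\RR_N(U)$, independent of $g$, such that
\begin{gather}
|\RR H|_k\le C_k\big(|H|_{k+d}+|U|_{k+d}|H|_d\big)\qquad(k\ge0),\label{R1}\\
|D\F\,\RR H-H|_0\le C\big(N^{-1}+|\F(U,g)|_d\big)|H|_d .\label{R2}
\end{gather}
Moreover, the $\om$-component of $\RR_N(U)(h',0)$ tends to $\Omega(h)$ as $N\to\infty$ and $(U,h')\to(\bar U,h)$ in $C^d$.
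\end{pro}

\begin{proof}
Let $H=(h',F)$, and let $y$ be given by Proposition \ref{pstrain} for the tensor $h'/2$. By Lemma \ref{lcoh}, solve
\[
\D_\om(X,\dot\om)=(F-D_re\,y)^{\le N},
\]
and extend $X$ to $S$ by $\mathcal E$. Let $\dot v$ be the variation of $v$ for which $\phi_v$ varies by $d\phi_v(X)$. It is a pointwise linear function of $X$, with coefficients depending on the $1$-jet of $v$. Define
\[
\RR H=(y+dr(X),\ \dot v,\ \dot\om).
\]
Estimate \eqref{R1} follows from \eqref{y1} and Lemma \ref{lcoh}.

The first component of $D\F\,\RR H$ is
\[
2\Upsilon_r(y)+\mathcal L_X(dr\cdot dr-\phi_v^*g).
\]
By \eqref{De}, the second is $D_re\,y+\D_\om(X,\dot\om)$, up to an error bounded by $C|e|_1|X|_1$. Now \eqref{R2} follows from \eqref{y2} and the bound $|F'-F'^{\le N}|_0\le CN^{-1}|F'|_2$, applied to $F'=F-D_re\,y$.

For $H=(h',0)$ we have $\dot\om=-\M(D_re_2\,y)/\om$. In the stated limit the fields $y$ are bounded in $C^3$. By \eqref{y2}, each of their $C^2$ limit points solves $2\Upsilon_{\bar r}(y)=h$. The uniqueness in Theorem \ref{t1} gives $\dot\om\to\Omega(h)$.
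\end{proof}

{\bf Proof of Theorem \ref{t2}.} Take $k_0=100d$. Throughout, $\ell$ and the constant $c$ in \eqref{family} are small. Constants may depend on $h$. Those attached to norms of order greater than $k_0$ may depend on the family $(g_t)$.

\medskip
{\bf Step 1. The scheme.} Let $S_\theta$ be smoothing operators that act as the identity on the component $\om$ and satisfy
\[
|S_\theta U|_{k+l}\le C_{k,l}\theta^l|U|_k,\qquad |(1-S_\theta)U|_k\le C_{k,l}\theta^{-l}|U|_{k+l}.
\]
Put
\[
\ell_j=\ell^{(9/8)^j},\qquad N_j=\ell_j^{-1/3},\qquad \theta_j=\ell_j^{-1/(32d)} .
\]
The interval of level $0$ is $[-\ell,\ell]$. Divide each interval of level $j$ into intervals of level $j+1$, its \emph{children}, with lengths between $\ell_{j+1}$ and $2\ell_{j+1}$. Let $t_I$ be the midpoint of $I$.

Assign $U_I=\bar U$ to the interval of level $0$. Suppose that $U_I$ has been assigned to an interval $I$ of level $j$. If $p(U_I)$ is not $N_j$-nonresonant, \emph{discard} $I$. Otherwise \emph{keep} it, define
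\begin{equation}\label{newton}
U_I(t)=U_I-S_{\theta_j}\RR_{N_j}(U_I)\,\F(U_I,g_t)\qquad(t\in I),
\end{equation}
and assign $U_{I'}=U_I(t_{I'})$ to each child $I'$ of $I$.

\medskip
{\bf Step 2. Convergence.} We prove by induction that, at level $j$,
\begin{equation}\label{ind}
|U_I-\bar U|_{3d}\le\ell^{1/4},\qquad |U_I|_k\le C_k\ell_j^{-1}\ \ (k\ge0),\qquad |\F(U_I,g_{t_I})|_{2d}\le\ell_j .
\end{equation}
For $j=0$ this follows from \eqref{family}. Assume it up to level $j$, and let $I$ be a kept interval of that level. For $t\in I$ we have $|\F(U_I,g_t)|_{2d}\le C\ell_j$. Put $U'=\RR_{N_j}(U_I)\F(U_I,g_t)$ and $G_k=\sup_t|g_t|_k$. By \eqref{F} and \eqref{R1},
\begin{equation}\label{incr}
|U'|_d\le C\ell_j,\qquad |U'|_{k-2d}\le C_k(|U_I|_k+G_k)\quad(k\ge2d).
\end{equation}
Since $\theta_j^{2d}=\ell_j^{-1/16}$, it follows that
\[
|U_I(t)|_k+G_k\le C_k\ell_j^{-1/16}(|U_I|_k+G_k).
\]
Iterate this from level $0$. We have $\prod_{i\le j}\ell_i^{-1/16}\le\ell_{j+1}^{-1/2}$, and $C_k^{j+1}\ell_{j+1}^{1/2}$ is bounded uniformly in $j$ and in $\ell\le1/2$. Hence $|U_I(t)|_k\le C_k\ell_{j+1}^{-1}$, with constants independent of $j$. This is the second bound in \eqref{ind}.

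The increment $U_I(t)-U_I$ is $O(\ell_j)$ in $C^0$ and $O(\ell_j^{-9/8})$ in $C^{100d}$. By interpolation it is $O(\ell_j^{1/2})$ in $C^{3d}$. Summing over the levels gives the first bound in \eqref{ind}.

Next, \eqref{incr} gives
\[
|(1-S_{\theta_j})U'|_d\le C\theta_j^{-97d}|U'|_{98d}\le C\ell_j^{97/32-1}\le C\ell_j^2 .
\]
So \eqref{F} and \eqref{R2} yield
\[
|\F(U_I(t),g_t)|_0\le C(N_j^{-1}+\ell_j)\ell_j+C\ell_j^2\le C\ell_j^{4/3}.
\]
Also $|\F(U_I(t),g_t)|_{99d}\le C\ell_j^{-9/8}$. Interpolation bounds the $C^{2d}$ norm by $C\ell_j^{5/4}\le\ell_{j+1}$. This completes the induction.

Suppose that $t$ lies in a kept interval $I_j$ at every level $j$. The increments of $U_{I_j}$ are $O(\ell_j)$ in $C^0$ and $O(\ell_j^{-9/8})$ in $C^{3k}$. So they are summable in $C^k$, for every $k$. The limit $U=(r,v,\om)$ is smooth and satisfies $\F(U,g_t)=0$ and $|U-\bar U|_d\le C\ell$. Thus $r_t=r\circ\phi_v^{-1}$ has the required properties. It remains to bound the total length of the discarded intervals.

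\medskip
{\bf Step 3. Motion of the invariants.} Write $p_I=p(U_I)$. If $I$ is a descendant of an interval $J$ of level $j$, then \eqref{incr} gives
\begin{equation}\label{drift}
|p_I-p_J|\le C\ell_j .
\end{equation}
In the same way, all values $p(U_J(t))$ lie in a ball $\mathbb B$ of radius $C\ell$ about $\bar p$. Differentiating \eqref{newton} on a kept interval $J$ of level $j$ gives
\[
\pl_tU_J(t)=S_{\theta_j}\RR_{N_j}(U_J)\,(\phi_v^*\pl_tg_t,0).
\]
By \eqref{family}, \eqref{ind} and Proposition \ref{pinv}, the components of $p(U_J(t))$ satisfy
\begin{equation}\label{speed}
|\pl_t\om|\ge|\Omega(h)|/2,\qquad |\pl_t\om|+|\pl_t\beta|\le C .
\end{equation}

\medskip
{\bf Step 4. The loss due to one divisor.} Call $(i,n,m)$ \emph{active} if it causes an interval to be discarded. This means that for some $I$ of some level $j$, the divisor $\mu=\mu^i_{nm}$ is among those tested at $N=N_j$, and $|\mu(p_I)|<\gamma n^{-1/8}$. In that case
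\begin{equation}\label{active}
|2m+i-1-\bar\om n|\le C(n\ell+1/n).
\end{equation}
So $|\nabla_p\mu|\le Cn^2$ on $\mathbb B$. Comparison with \eqref{dio2} gives $\gamma n^{-1/32}\le Cn^2\ell$, that is,
\begin{equation}\label{nstar}
n\ge n_*:=c\,\ell^{-32/65}.
\end{equation}
In particular $n$ is large. By \eqref{active}, $|\pl_\om\mu|\ge cn^2$ on $\mathbb B$, while $|\pl_\beta\mu|\le1$. So \eqref{speed} gives, on every kept interval $J$,
\begin{equation}\label{mono}
\big|\pl_t\,\mu(p(U_J(t)))\big|\ge cn^2 .
\end{equation}

Put $\delta=n^{-17/8}$. By \eqref{nstar}, $\delta<\ell$. Let $j_*$ be the last level with $\ell_{j_*}\ge\delta$. An interval discarded because of $(i,n,m)$ has level $j>j_*$, since $\ell_j=N_j^{-3}\le n^{-3}<\delta$. By \eqref{drift}, each interval $J$ of level $l\le j_*+1$ in its chain of ancestors, itself included, satisfies
\begin{equation}\label{close}
|\mu(p_J)|\le Cn^2\max(\ell_l,\delta).
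\end{equation}
By \eqref{mono}, the children of a kept interval of level $l-1$ that satisfy \eqref{close} have total length at most $C\max(\ell_l,\delta)$. For $l\le j_*$ there are therefore at most $C$ of them. So the intervals discarded because of $(i,n,m)$, at all levels together, have total length at most $C^{j_*+1}\delta$. Since $(9/8)^{j_*}\le C\log n$, this is at most
\begin{equation}\label{loss}
C(\log n)^Cn^{-17/8}\le Cn^{-67/32}.
\end{equation}

\medskip
{\bf Step 5. Counting the divisors.} Let $P\ge n_*$, and fix $i$. For distinct pairs $(n,m)$ with $P\le n<2P$, the numbers $\bar\om n-2m$ differ by at least $cP^{-33/32}$, by \eqref{dio2}. For active triples they lie in an interval of length $C(P\ell+1/P)$, by \eqref{active}. So the number of active triples with $P\le n<2P$ is at most
\[
C\big(P^{65/32}\ell+P^{1/32}\big)\le CP^{66/32}\ell,
\]
where we used $P^{65/32}\ell\ge c$. Multiply by \eqref{loss} and sum over $P=2^ln_*$, $l\ge0$. The discarded intervals have total length at most
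\[
C\ell\,n_*^{-1/32}\le C\ell^{1+1/65}.
\]
This proves the theorem. \hfill$\Box$

\medskip
{\bf Proof of Theorem \ref{t3}.} We parametrize surfaces by $\nu$, so that $G$ is the round metric. Let $\varphi$ be the polar angle and $x$ the longitude. For a surface of revolution,
\[
A=(f''+f)\,d\varphi^2+(f+f'\cot\varphi)\sin^2\varphi\,dx^2 .
\]
For the dumbbell of Section 1, the two coefficients in parentheses are $1+\frac32\cos2\varphi$ and $2+\frac12\cos2\varphi$, so \eqref{curv} holds. In general, \eqref{curv} implies that $A_{xx}>0$ away from the poles, that \eqref{cross} holds, and that $T$ is a rotation. Thus Lemma \ref{lnormal} applies to $r_*$, with $x$ the longitude and $s$ a function of $\varphi$.

\medskip
{\bf Step 1. The Diophantine condition.} Replace $f$ by $f+t\psi$, with $\psi$ from Lemma \ref{ltwist}. For small $t$ the neck is the same annulus. The new rotation number and the new coordinate $s_t$ are determined by
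\[
\om_t\int_{-1}^{s_t}\sqrt{1-s'^2}\,ds'=\int_{-1}^s\sqrt{-\om_0^2q-e_2}\,ds',\qquad s_t(1)=1,
\]
where $e_2$ is computed for the new surface with $\om=\om_0$. Since $e_2$ vanishes near $s=\pm1$, the function $s_t$ is smooth in $(s,t)$ up to the boundary. So $(\om_t,\beta_t)$ is smooth in $t$, and
\[
\pl_t\om_t|_{t=0}=-\M\dot e_2/\om_0\neq0 .
\]
For large $n$, only $O(n)$ values of $m$ can violate \eqref{dio} for small $t$. Each does so on a set of $t$ of measure $O(n^{-2-1/32})$, because $|\pl_t\mu^i_{nm}|\ge cn^2$ there. By the Borel--Cantelli lemma, \eqref{dio} holds for almost every small $t$. Fix such a $t$, and call the resulting function $f$ again.

\medskip
{\bf Step 2. Infinitesimal rigidity.} Fix a closed band of latitudes inside a cap. Let $\mathcal X$ be a small open neighborhood of $0$ in the space of smooth functions of $\varphi$ supported in the band. Adding $\psi\in\mathcal X$ to $f$ changes neither the neck nor $(\om,\beta)$.

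On the mode $e^{inx}$, the operator $L$ of $f+\psi$ is a Sturm--Liouville operator in $\varphi$. Its leading coefficient $A_{xx}/\sin\varphi$ is positive and tends to zero at the poles. By constancy of the Wronskian, at most one solution, up to a factor, is smooth at a given pole. For $|n|\le1$ the smooth kernel therefore consists of linear functions.

For $n\ge2$, let $\mathcal X_n$ be the set of $\psi$ for which the mode $n$ has no smooth kernel. It is open, by continuous dependence for ordinary differential equations. We show that it is dense. Let $\psi\notin\mathcal X_n$, with kernel element $\zeta\ne0$. Suppose that $\psi+t_j\psi_1\notin\mathcal X_n$ for a sequence of nonzero $t_j\to0$. The corresponding kernel elements $\zeta_j$, normalized to agree with $\zeta$ near a pole, converge to $\zeta$. The operator $L$ is symmetric and depends linearly on $f$. So $\int\bar\zeta\,A_{\psi_1}^c:A_{\zeta_j}=0$. Passing to the limit and integrating by parts, we get
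\begin{equation}\label{cubic}
\int\psi_1\,\big(\det A_{\re\zeta}+\det A_{\im\zeta}\big)=0 .
\end{equation}
The expression in parentheses depends only on $\varphi$. On the cap, $A_{\re\zeta}$ and $A_{\im\zeta}$ are trace-free with respect to the positive definite form $A_{f+\psi}$. So the expression is negative wherever $A_\zeta\ne0$. If $A_\zeta$ vanished on the band, $\zeta$ would be linear there. As $n\ge2$, it would vanish there, and hence everywhere. So \eqref{cubic} fails for a suitable $\psi_1$, and $\mathcal X_n$ is dense.

By Baire's theorem there are arbitrarily small $\psi\in\bigcap_{n\ge2}\mathcal X_n$. For these, Lemma \ref{lred}$(iv)$ gives \eqref{rig}. This proves $(i)$.

\medskip
{\bf Step 3. Gaussian measures.} Let $\mathcal V$ be an open neighborhood of the metric of $r_*$. By $(i)$, it contains a metric $\bar g$ to which Theorem \ref{t2} applies. Let $\mathcal W$ be the set of embeddable metrics in $\mathcal V$. It is a Souslin set, and hence is measurable.

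Since $\mathbb P$ has full support, its Cameron--Martin space is dense, and translation by any element of that space preserves null sets \cite{Bo}. Choose $h$ in it with $\Omega(h)\ne0$. For small $\ell$, Theorem \ref{t2} gives an open neighborhood $\mathcal V'$ of $\bar g$ such that, for every $g\in\mathcal V'$, the set of $t\in[-\ell,\ell]$ with $g+th\in\mathcal W$ has measure at least $\ell$. We have $\mathbb P(\mathcal V')>0$. By Fubini's theorem, $\mathbb P(\mathcal W-th)>0$ for some $t$. Therefore $\mathbb P(\mathcal W)>0$. \hfill$\Box$

\end{document}
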